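# Antiprismatic self-shrinkers of genus $kg$ for all $g$ and $k$

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all integers $g,k\ge1$ we construct a properly embedded self-shrinker in $\mathbb R^3$ of genus $kg$ that has the symmetries of the genus-$g$ Costa–Hoffman–Meeks surface and meets the horizontal plane in $g+1$ lines. We also prove the conjecture of Hoffman, Martín and White that their critical mean curvature flows produce shrinkers of genus $2g$ for every $g\ge1$.

## 1. Introduction

A *shrinker* is a smooth, properly embedded surface $\Sigma\subset\mathbb R^3$ with $\vec H=-x^\perp/2$. Equivalently, it is minimal for the Gaussian metric $e^{-|x|^2/4}\delta$.

Fix $g\ge1$, put $m=g+1$, and use cylindrical coordinates $(r,\theta,z)$. Let $O$ be the origin, $Z$ the $z$-axis, and
$$P=\{z=0\},\qquad Q=P\cap\{r^m\sin m\theta=0\},\qquad L_\pm=P\cap\{\pm r^m\sin m\theta>0\}.$$
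The wedge $W=\{|\theta|\le\pi/2m\}$ has faces $\Pi_\pm=\{\theta=\pm\pi/2m\}$ and contains one ray $Q_0$ of $Q$. Let $K$ be the group generated by the reflections in these faces, let $\rho$ be the half-turn about $Q_0$, and let $G=K\cup\rho K$. Call a shrinker **$g$-symmetric** if it is $G$-invariant and $\Sigma\cap P=Q$.

### Previous results

Shrinkers of genus $kg$ with this symmetry were known in the following cases.

* **$k=1$.** Kapouleas–Kleene–Møller [KKM] and Nguyen [Ng] treated large $g$, and Buzano–Nguyen–Schulz [BNS] all $g$. Hoffman–Martín–White [HMW] obtained examples for all $g$ as singularity models.
* **$k=2$, $g$ large.** These are the new examples of [HMW]. They have three ends. The construction gives a shrinker of genus $g$ or $2g$ for every $g$, and [HMW, §8] conjectures that the genus is always $2g$.
* **$k$ even, $g$ large depending on $k$.** Shao–Zou [SZ] constructed examples with $k+1$ ends by gluing.

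### New results

**Theorem A.** *For all $g,k\ge1$ there is a connected $g$-symmetric shrinker of genus exactly $kg$.*

**Theorem B.** *The conjecture of [HMW, §8] is true. Thus, for every $g\ge1$, there is a closed embedded surface in $S^2\times\mathbb R$ whose mean curvature flow has a singularity at which every shrinker $\Sigma$ is $g$-symmetric of genus $2g$. Moreover $\Sigma\setminus P$ has genus $0$, and the entropy of $\Sigma$ is bounded independently of $g$.*

Theorem A removes the largeness assumption on $g$. To my knowledge it gives the first examples with $k\ge3$ odd, and the first examples of unbounded genus for a fixed $g$. The genera are those of Lawson's minimal surfaces $\xi_{g,k}\subset S^3$.

Theorem B rests on a structure theorem.

**Theorem C.** *The mean curvature of a $g$-symmetric shrinker of genus $g$ vanishes only on $Q$. In particular, its upper half is a radial graph.*

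We do not determine the number of ends of our shrinkers. For $k\ge3$ we do not claim that they arise from closed flows.

To prove Theorem A, we approximate Gaussian space by Riemannian $3$-spheres (§2) and count minimal surfaces there modulo $2$ (§3). The count adapts the parity theorem of Hoffman–White [HW] and the corner rounding of Hoffman–Traizet–White [HTW]. We then prove an area bound (§4) and show that no genus escapes in the limit (§5). Theorems C and B are proved in §§6–7, independently of Theorem A.

### Results used

We use Allard's interior and boundary regularity theorems, removal of isolated singularities of embedded minimal surfaces with finite total curvature, and the standard theory of Brakke flows [Il, W4]. We also use the following.

**(T1)** [W1, W2] Properly embedded minimal surfaces with locally bounded area and genus, in smoothly converging metrics on a $3$-manifold, subconverge to a smooth embedded minimal surface. The convergence is smooth, with multiplicity, off a discrete set. It is smooth everywhere along components of multiplicity one. Two-sided components of higher multiplicity are stable. For surfaces with smoothly converging boundaries and bounded area and total curvature, smooth subconvergence off a finite set holds up to the boundary.

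**(T2)** [Wa], [SW, Appendix A] A shrinker $\Sigma$ of finite genus has quadratic area growth and finitely many ends. Each end is smoothly asymptotic to a cone, or to a cylinder of radius $\sqrt2$ about a ray from $O$. The links of the cones and the directions of the rays are pairwise disjoint simple closed curves and points in $S^2$. For $\omega\in S^2$, each limit of $\Sigma-R\omega$ as $R\to\infty$ is empty, or is a plane or cylinder of multiplicity one.

**(T3)** [CHH, Theorem 1.2] Let $\lambda_*=\sqrt{2\pi/e}<2$, the entropy of the cylinder. A properly embedded minimal surface or translator in $\mathbb R^3$ with entropy at most $\lambda_*$ is a plane or a bowl soliton.

**(T4)** [Gr, Zh] Under curve shortening flow, a simple closed curve in $S^2$ either shrinks to a round point, or bisects the area and converges to a great circle.

**(T5)** [GNY] Let $\mu$ be a finite non-atomic measure on $\mathbb R^2$. For each $n$ there are $n$ annuli $\{r_i\le|y-y_i|<R_i\}$, each of measure at least $c\mu(\mathbb R^2)/n$, whose doubles $\{r_i/2\le|y-y_i|<2R_i\}$ are disjoint. Here $c>0$ is absolute.

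## 2. Closing up Gaussian space

Let $\sigma=\log|x|$. Identify $\mathbb R^3\setminus\{O\}$ with $\mathcal C=S^2\times\mathbb R$, with product metric $\gamma_0$. In §§2–3 we replace $P,Q,Z,W,\Pi_\pm$ by their closures in $S^3=\mathbb R^3\cup\{\infty\}$. We write $N$ for the closed upper half of $S^3$ and call $O,\infty$ the *poles*.

Fix a large integer $j$. Choose a smooth function $b=b_j(\sigma)$ such that:

* $b=\frac12e^{2\sigma}-2$ for $\sigma\le j$;
* $b$ is nondecreasing on $[j,j+1]$ and equals a constant $\bar b$ on $[j+1,\,j+1+j\bar b]$;
* $b=2\tanh(\sigma-c_j)$ for $\sigma\ge c_j+1$, where $c_j$ is large;
* $b\ge1$ and $|b'|\le4b$ for $\sigma\ge2$.

Choose also a smooth nonincreasing $a(\sigma)$ with $a=1$ for $\sigma\le j$ and $a\ge0$ for $\sigma\le c_j+1$. Require $a\ge-b/2$ everywhere, with equality for large $\sigma$.

Define $\varphi$ and $f$ by $\varphi'=a\varphi$ and $f'=b+2a$, with $\varphi=|x|$ and $f=|x|^2/4$ for $\sigma\le j$. The metric $\hat\gamma=\varphi^2\gamma_0$ is Euclidean on $B_{e^j}$ and round near $\infty$, where $f$ is constant. So $e^{-f}\hat\gamma$ is a smooth metric on $S^3$ that is Gaussian on $B_{e^j}$. It equals $e^{-h}\gamma_0$ with $h'=b$.

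For a linear function $\ell$, put $\hat\ell=\varphi\,\ell(x/|x|)$. This is smooth on $S^3$. Its $\hat\gamma$-Hessian has radial eigenvalue $a'\hat\ell/\varphi^2$ and tangential eigenvalues $-(1-a^2)\hat\ell/\varphi^2$. Hence, for each tangent $2$-plane $T$,
$$\operatorname{div}_T\nabla\hat\ell-\nabla f\cdot\nabla\hat\ell=-V\hat\ell,$$
$$\varphi^2V=-a'q+(1-a^2)(2-q)+a(b+2a)\ \ge\ 1+a^2+ab.$$
Here $q\in[0,1]$ is the squared length of the projection of the unit radial vector to $T$. By our choices $V$ has a positive lower bound, and $V=\frac12$ on $B_{e^j}$.

We now perturb the metric. Let
$$U=\{1<|x|<2,\ \operatorname{dist}(x,Q)>\sin(\pi/2m)\}.$$
Fix a $K$-invariant $\chi\ge0$ in $C_c^\infty(U)$ that is not identically zero on any component of $P\setminus Q$. Put
$$\psi=\varepsilon z\chi+\psi_1,\qquad F=f+\psi,\qquad \gamma=e^{-F}\hat\gamma .$$
Here $\varepsilon>0$, and $\psi_1$ is a smooth $K$-invariant function, chosen in §3, that vanishes outside $U\cap\{z>0\}$. We require $\|\psi\|_{C^j}\le1/j$.

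Let $\ell_\pm$ be the unit linear function that vanishes on $\Pi_\pm$ and is positive inside $W$. For $\ell\in\{z,\ell_+,\ell_-\}$ we have $\nabla\psi\cdot\nabla\ell\ge0$ on $\{\ell=0\}$. Therefore $\nabla\psi\cdot\nabla\ell\ge-\ell/4$ on $\{\ell\ge0\}$, and
$$\operatorname{div}_T\nabla\hat\ell-\nabla F\cdot\nabla\hat\ell\le-\tfrac12V\hat\ell\qquad\text{on }\{\ell\ge0\}.\tag{1}$$
On a $\gamma$-minimal surface the left side is the drift Laplacian $\Delta_F\hat\ell=e^F\operatorname{div}(e^{-F}\nabla\hat\ell)$.

Call a $K$-invariant metric *admissible* if $N$ is weakly mean convex and no nonzero stationary $2$-varifold is supported in $N$. The second condition is open, by varifold compactness.

**Lemma 2.1.** *The metrics $e^{-s\hat z}\gamma$, $s\ge0$, are admissible. For $s>0$, $N$ is strictly mean convex. No component of $P\setminus Q$ is $\gamma$-minimal.*

*Proof.* The mean curvature vector of $P$ is a positive multiple of $\nabla(F+s\hat z)^\perp$. This gives the assertions about $P$.

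Inequality (1) for $\ell=z$ remains true with $F+s\hat z$ in place of $F$. Testing a stationary varifold in $N$ with $\nabla\hat z$ therefore shows that it is supported in $P$. By the constancy theorem it is a multiple of $P$. Since $P$ is not minimal, it is zero. ∎

## 3. Counting minimal surfaces

### Boundaries and surfaces

For signs $\alpha,\beta$ and small $t>0$, define a smooth $K$-invariant curve $\Gamma_t^{\alpha\beta}\subset P$ as follows. Replace the part of $Q_0$ within distance $t$ of $O$ by an arc that turns into $L_\alpha$ and meets $\Pi_\alpha$ orthogonally at distance $t/2$ from $O$. Use dilates of one fixed arc, in normal coordinates. Do the same at $\infty$ with sign $\beta$, and take the $K$-orbit.

If $\alpha=\beta$, the result consists of $m$ circles. Otherwise it is one circle separating the poles.

Let $\Gamma$ be a smooth closed $K$-invariant curve in $P\setminus\{O,\infty\}$. Let $\mathcal S_k(\Gamma)$ be the set of compact embedded $K$-invariant minimal surfaces $S\subset N$ such that
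$$S\cap P=\partial S=\Gamma,\qquad S\cap W\text{ is a closed disc},\qquad \#\big((S\setminus\Gamma)\cap Z\big)=k.$$
Define $\mathcal S_k(Q)$ in the same way, with the smoothness requirement that $S\cup\rho S$ be a smooth closed embedded surface. All these surfaces meet $Z$ and $\Pi_\pm$ orthogonally. By Hopf's lemma they are transverse to $P$ along the boundary, except at the poles.

Call $S$ *nondegenerate* if it has no nonzero bounded $K$-equivariant Jacobi field vanishing on $\partial S$. For $\Gamma=Q$, such fields extend by reflection and removal of singularities to $G$-equivariant Jacobi fields on $S\cup\rho S$.

Near each pole, $S\in\mathcal S_k(Q)$ is a graph over the closure of $L_+$ or of $L_-$. This defines its *sign* at that pole. The boundary of $S\cap W$ consists of $Q_0$ and an arc from $O$ to $\infty$ that changes face at each of the $k$ axis points. So if the sign at $O$ is $\alpha$, the sign at $\infty$ is $(-1)^k\alpha$.

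The connected surface $M=S\cup\rho S$ is tiled by $2m$ polygons with the same $2k+2$ vertices. Its Euler characteristic is $(2k+2)-m(2k+2)+2m=2-2kg$. Thus
$$\operatorname{genus}(M)=kg.\tag{2}$$

### Compactness and nondegeneracy

**Lemma 3.1.** *Let admissible metrics converge smoothly to an admissible metric, and let $S_i\in\mathcal S_k(\Gamma_i)$ for these metrics. Suppose that either $\Gamma_i\to\Gamma$ smoothly, or $\Gamma=Q$ and $\Gamma_i$ is $Q$ or $\Gamma^{\alpha\beta}_{t_i}$ with $t_i\to0$. In the latter case let all the metrics be $\gamma$. Suppose no component of $P\setminus\Gamma$ is minimal in the limit metric.*

*Then a subsequence converges smoothly with multiplicity one, away from the poles if $\Gamma=Q$, to an embedded minimal surface $S$ with $S\cap P=\Gamma$. If $\Gamma=Q$, then $S\cup\rho S$ is smooth.*

*Proof.* We have
$$\operatorname{area}(S_i)\le C\operatorname{length}(\Gamma_i),\tag{3}$$
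since otherwise the varifolds $S_i/\operatorname{area}(S_i)$ would subconverge to a stationary varifold in $N$. Gauss–Bonnet then bounds the total curvature. By (T1), a subsequence converges smoothly, with multiplicity, off a finite set.

No limit sheet has an interior point in $P$. Otherwise the strong maximum principle would make a whole component of $P\setminus\Gamma$ minimal. So there is only one sheet along $\Gamma$. A component of the limit containing no arc of $\Gamma$ would be a stationary varifold in $N$. Hence the multiplicity is one everywhere, and the convergence is smooth off $P$.

Consider an exceptional point in $P$, other than a pole when $\Gamma=Q$. Since the total curvature is finite, a punctured neighbourhood of it in $S$ consists of punctured discs and, if the point is on $\Gamma$, one half-disc. A punctured disc would extend smoothly and touch $P$, which we have excluded. The half-disc is embedded and lies on one side of $P$, so it is unbranched and has density $1/2$. Allard's boundary theorem gives smooth convergence there.

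If $\Gamma=Q$, the metric is $G$-invariant near $Q$. So $S\cup\rho S$ is smooth by Schwarz reflection and removal of singularities. ∎

We choose $\psi_1$ so that **all surfaces in all $\mathcal S_k(Q)$ are nondegenerate**. This is the usual Sard–Smale argument [W3], applied to $G$-equivariant normal graphs over $S\cup\rho S$. We check its transversality condition.

For generic $R\in(1,2)$, the arc of $S\cap W\cap\partial B_R$ that starts on $Q_0$ ends on a face of $W$, at a point of $U\cap\{z>0\}$. A variation $\dot\psi_1$ changes the minimal surface equation by $(\nabla\dot\psi_1)^\perp$. An equivariant Jacobi field orthogonal to all these changes vanishes on $S\cap U$, and hence everywhere. This is the required transversality.

By Lemma 3.1, Allard's theorem at the poles, and nondegeneracy, each $\mathcal S_k(Q)$ is finite.

### Parity for smooth boundaries

**Lemma 3.2** (cf. [HW]). *Suppose all surfaces in $\mathcal S_k(\Gamma_t^{\alpha\beta})$ are nondegenerate. Their number is odd if $k=0$ and $\alpha=\beta$, or if $k=1$ and $\alpha\ne\beta$. Otherwise it is even.*

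*Proof.* Deform the metric through $e^{-s\hat z}\gamma$, $0\le s\le1$. At the same time, isotope the boundary $K$-equivariantly to very small circles. If $\alpha=\beta$ these are $m$ circles centred on mirror planes. If $\alpha\neq\beta$ there is one circle, centred at $O$.

We first count the surfaces at $s=1$. By (3) and monotonicity they lie near the centres of the circles. By convexity of small balls they lie in balls of size comparable to the circles. After rescaling they converge to flat discs of multiplicity one, smoothly by Allard's theorems. The implicit function theorem shows that there is exactly one such surface, with one disc for each circle, and that it is nondegenerate. It lies in $N$ by strict mean convexity. It has $k=0$ in the first case and $k=1$ in the second.

By Sard–Smale, make a small $K$-invariant perturbation of the path of metrics in the interior of $N$, fixing its endpoints, so that the pairs $(s,S)$ form a $1$-manifold. Lemma 3.1 shows that this manifold is compact. So it has an even number of boundary points. ∎

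### Rounding the corners

Fix $\alpha,\beta$ and write $\Gamma_t=\Gamma_t^{\alpha\beta}$. For $S\in\mathcal S_{k'}(Q)$, let $e(S)\in\{0,1,2\}$ be the number of poles at which the sign of $S$ differs from that of the rounding.

**Lemma 3.3.** *Fix $k$. For small $t$, all surfaces in $\mathcal S_k(\Gamma_t)$ are nondegenerate. They are in bijection with the surfaces $S\in\bigcup_{k'}\mathcal S_{k'}(Q)$ that satisfy $k'+e(S)=k$.*

*Proof.* **Step 1: approximate solutions.** Near a pole, $S$ is the graph over $L_{\alpha'}$ of a smooth function $u=O(|y|^2)$, in normal coordinates $y$. Let $\Omega_t$ be the region bounded by $\Gamma_t$ that agrees with $L_{\alpha'}$ for $|y|>t$. Replace this graph by the graph over $\Omega_t$ of $\chi_0(|y|/t)u$, where $\chi_0=0$ on $[0,1]$ and $\chi_0=1$ on $[2,\infty)$.

Doing this at both poles gives a surface $S_t$ with boundary $\Gamma_t$. The piece $S_t\cap W$ is homeomorphic to $S\cap W$. The region $\Omega_t$ contains the pole exactly when the signs differ there. So $S_t$ has $k'+e(S)$ axis points.

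Let $d_t=t+\operatorname{dist}(\cdot,\{O,\infty\})$. For $K$-equivariant normal fields on $S_t$ put
$$\|v\|_2=\sup_p d_t(p)^{-1}|v|_{C^{2,1/2},p},\qquad \|w\|_0=\sup_p d_t(p)\,|w|_{C^{0,1/2},p}.$$
The local norms are taken on the ball of radius $d_t(p)/10$ about $p$, with $d_t(p)$ as the unit of length for derivatives. The mean curvature of $S_t$ has $\|\cdot\|_0$-norm $O(t)$. On a ball $\|v\|_2\le c$, the mean curvature operator for normal graphs has second derivative bounded independently of $t$.

**Step 2: exactly one solution near $S_t$.** We claim that the Jacobi operators $J_t$, with zero boundary values, have uniformly bounded inverses. They have index zero. So if the claim fails, there are $t_i\to0$ and $v_i$ with $\|v_i\|_2=1$ and $\|J_{t_i}v_i\|_0\to0$. By Schauder estimates, $|v_i(p_i)|\ge c\,d_{t_i}(p_i)$ at some points $p_i$.

If the $p_i$ stay away from the poles, a limit contradicts the nondegeneracy of $S$.

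Otherwise rescale by $1/d_{t_i}(p_i)$. We obtain a nonzero harmonic function $v$ on a planar region $\Omega_\tau$, $\tau\ge0$, with zero boundary values and $|v|\le C(\tau+|y|)$. Outside the disc of radius $\tau$, this region consists of sectors of angle $\pi/m$. On each sector $v$ is a sum of modes $r^{\pm nm}\sin nm\theta$ with $n\ge1$. Since $m\ge2$, the growing modes vanish. If $\tau=0$, so do the decaying modes. If $\tau>0$, then $v\to0$ at infinity and the maximum principle applies. In both cases $v=0$, which proves the claim.

By the contraction principle there is $\delta_0>0$ such that, for small $t$, exactly one equivariant minimal graph over $S_t$ with boundary $\Gamma_t$ has $\|v\|_2\le\delta_0$. It satisfies $\|v\|_2=O(t)$, and it is embedded and nondegenerate.

Its interior lies in $\{z>0\}$. Away from the poles, this follows from the transversality of $S$ to $P$. Near the poles, where $P$ is minimal, it follows from the maximum principle on small domains.

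**Step 3: there are no other solutions.** Let $S_i\in\mathcal S_k(\Gamma_{t_i})$ with $t_i\to0$, and let $S$ be a limit from Lemma 3.1. The construction of $S_t$ applies to $S$. It suffices to show that $S_i$ is a graph over $S_{t_i}$ with $\|v_i\|_2\to0$. This also shows that $S\in\mathcal S_{k'}(Q)$ with $k'+e(S)=k$.

Work in normal coordinates at a pole. The varifold $M_i=S_i+\rho S_i$ is stationary outside $B_{t_i}$, and its first variation has mass $O(t_i)$. For $t_i\le R\le\delta$, monotonicity gives
$$\frac{\operatorname{area}(M_i\cap B_R)}{\pi R^2}\le(1+C\delta)\frac{\operatorname{area}(M_i\cap B_\delta)}{\pi\delta^2}+C\frac{t_i^2}{R^2}.$$
Suppose $R_i\to0$ and $R_i/t_i\to\infty$. Since $S\cup\rho S$ is smooth, each limit of $M_i/R_i$ is a stationary integral varifold with area ratios at most $1$ about the origin. Its support contains $Q$, so it is $P$ with multiplicity one. By Allard's theorem the convergence is smooth away from the origin. By continuity across scales, $S_i$ is a graph over the same $L_{\alpha'}$ at all these scales.

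Consequently, outside a compact set, a limit of $M_i/t_i$ is a minimal graph whose gradient tends to zero. Such a graph has height $c_1\log r+c_2+O(1/r)$. It contains the ends of $Q$, so $c_1=c_2=0$. By the maximum principle, the limit of $S_i/t_i$ lies in $P$. By the constancy theorem it is $\Omega_1$ with multiplicity one, and by Allard's theorems the convergence is smooth.

Thus $S_i$ and $S_{t_i}$ have the same smooth limits at every scale $d_{t_i}$. This says that $\|v_i\|_2\to0$. ∎

**Proposition 3.4.** *For every $k\ge0$, the set $\mathcal S_k(Q)$ is nonempty.*

*Proof.* Let $n_k^\alpha$ count the surfaces in $\mathcal S_k(Q)$ with sign $\alpha$ at $O$, and put $n_k^\alpha=0$ for $k<0$. Take $\beta=(-1)^k\alpha$. Lemmas 3.2 and 3.3 give
$$n_k^\alpha+n_{k-1}^{\alpha}+n_{k-1}^{-\alpha}+n_{k-2}^{-\alpha}\equiv\begin{cases}1,&k=0,1,\\0,&k\ge2\end{cases}\pmod2 .$$
By induction every $n_k^\alpha$ with $k\ge0$ is odd. ∎

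## 4. The limit shrinker

Fix $k\ge1$. For each $j$ choose $S_j\in\mathcal S_k(Q)$ and put $M_j=S_j\cup\rho S_j$. From now on, constants may depend on $g$ and $k$ but not on $j$.

In $\{\sigma\ge2\}$, with respect to the product metric $\gamma_0$, the surface $M_j$ satisfies
$$\vec H=-b\,\partial_\sigma^\perp,\qquad \Delta\sigma=-b\,|\partial_\sigma^\perp|^2.\tag{4}$$
Let $\Phi_j(c)=\int_{M_j\cap\{\sigma=c\}}|\nabla\sigma|$. Since $M_j$ passes smoothly through $\infty$, we have $\Phi_j(c)\to2\pi$ as $c\to\infty$. Hence
$$\Phi_j(c)=2\pi+\int_{M_j\cap\{\sigma>c\}}b\,|\partial_\sigma^\perp|^2 .\tag{5}$$
The coarea formula and $b\ge1$ then give
$$\Phi_j(c+1)\le\operatorname{area}_{\gamma_0}(M_j\cap\{c\le\sigma\le c+1\})\le2\Phi_j(c).\tag{6}$$

**Lemma 4.1.** *The Euclidean area of $M_j\cap B_R$ is at most $CR^2$ for $R\le e^j$. Also $\Phi_j(3)\le C$.*

*Proof.* Let $A=\operatorname{area}(M_j\cap B_{e^3})$. By (6), $\Phi_j(3)\le CA$. Monotonicity for $R\le e^3$, and (5)–(6) for larger $R$, give $\operatorname{area}(M_j\cap B_R)\le CAR^2$. It remains to bound $A$.

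Let $\epsilon>0$ be small. Use a logarithmic cutoff near $O$ and the Gaussian decay of $e^{-F}$. This gives $\delta>0$ and a radial cutoff $\zeta\in C_c^\infty(\mathbb R^3\setminus\{O\})$, both independent of $j$, with $\zeta=1$ on $B_{e^3}\setminus B_\delta$ and
$$\operatorname{area}(M_j\cap B_\delta)\le A/2,\qquad\int_{S_j}|\nabla\zeta|^2e^{-F}\le\epsilon A$$
for large $j$.

The disc $D=S_j\cap W$ has $k+2$ vertices. Each of its sides lies in $Q_0$, $\Pi_+$ or $\Pi_-$. Map $D$ conformally onto the unit disc. Apply (T5), with $n=k+3$, to the area measure of $D\cap(B_{e^3}\setminus B_\delta)$.

One of the doubled annuli contains no vertex. It meets the unit circle in at most two arcs, so it meets at most two sides. The standard cutoff for this annulus is a function $0\le\eta\le1$ on $D$ such that:

* $\int_D|\nabla\eta|^2\le C$;
* $\eta\zeta=1$ on a subset of $D\cap B_{e^3}$ of area at least $cA$;
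* the support of $\eta$ misses one of $Q_0,\Pi_+,\Pi_-$.

Accordingly, let $\ell$ be $z$, $\ell_+$ or $\ell_-$, so that $\ell>0$ on the support of $\eta$. Along a face of $W$, the outward conormal $n$ of $D$ is the outward normal of $W$. Hence $\partial_nz=0$ on both faces, and $\partial_n\ell_\pm=\cos(\pi/m)\ge0$ on $\Pi_\mp$. On $Q_0$ we have $|\partial_n\ell_\pm|/\ell_\pm\le C/|x|$.

Put $w=\eta\zeta$. Multiply (1) by $w^2/\ell$ and integrate by parts:
$$\frac14\int_Dw^2e^{-F}\le\int_D|\nabla w|^2e^{-F}+C\int_{Q_0}\frac{\zeta^2}{|x|}.$$
Thus $cA\le2\epsilon A+C(\epsilon)$, with $c>0$ independent of $\epsilon$. Take $\epsilon<c/4$. ∎

**Lemma 4.2.** *A subsequence of the $M_j$ converges in $\mathbb R^3$, smoothly and with multiplicity one, to a $G$-invariant shrinker $\Sigma\supset Q$. A component of $\Sigma$ other than $P$ meets $P$ only within $Q$.*

*Proof.* Apply (T1) to $S_j$ and to $\rho S_j$ in $\mathbb R^3\setminus Q$, and to $M_j$ in $\mathbb R^3\setminus(P\cap\overline U)$. Limit sheets that touch coincide. So the limit is a shrinker $\Sigma$, and the convergence is smooth, with multiplicity, off a discrete set.

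A component through a point of $P\setminus Q$ lies locally on one side of $P$, so it equals $P$. Every other component has multiplicity one by (T1), since there are no stable shrinkers with polynomial area growth [CM].

Suppose $P$ occurs with multiplicity greater than one. Over large compact connected subsets of $P$ avoiding the discrete set, the sheets are ordered graphs. The half-turns reverse this order, so $Q$ lies in the middle sheet. The top sheet therefore lies in $\{z>0\}$, and $\Delta_Fz\le-z/4$ on it. Multiplying by $w^2/z$ and passing to the limit gives
$$\tfrac14\int_Pw^2e^{-|x|^2/4}\le\int_P|\nabla w|^2e^{-|x|^2/4}$$
for all $w$ compactly supported off the discrete set. Points have zero capacity, so we may let $w\to1$. This is a contradiction. ∎

## 5. No genus is lost

In this section we use the metric $\gamma_0$. The idea, as in elliptic regularization [Il], is that (4) makes the level curves of $M_j$ move approximately by curve shortening flow on $S^2$. The corresponding time is
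$$s_j(\sigma)=\int_{j+1}^\sigma\frac{d\sigma'}{b(\sigma')}.$$
Let $\sigma_j(s)$ be the inverse function, and let $M_j(s)$ be $M_j$ translated by $-\sigma_j(s)$ along $\mathbb R$. We abbreviate $s_j(\sigma(p))$ to $s_j(p)$.

Let a compactly supported test function $\Psi$ be translated with velocity $b(\sigma_j(s))\partial_\sigma$. Using (4) and integrating the tangential part by parts, we get
$$\frac d{ds}\int_{M_j}\Psi=\int_{M_j}\kappa\,\big(\vec H\cdot\nabla\Psi-|\vec H|^2\Psi\big),\qquad \kappa=\frac{b(\sigma_j(s))}{b(\sigma)}.\tag{7}$$

Fix a cutoff $\chi_1$ supported in $[0,1)$ and equal to $1$ on $[0,\frac12]$. With $d=\operatorname{dist}(\cdot,p)$, define
$$\Theta_j(p,\tau)=\int_{M_j}\Psi_{p,\tau},\qquad\Psi_{p,\tau}=\frac{\chi_1(d)^2}{4\pi\tau}\,e^{-d^2/4\tau}.$$

**Lemma 5.1.** *We have $\operatorname{area}(M_j\cap B(p,R))\le CR^2$ whenever $\sigma(p)\ge4$ and $R\le1$. Moreover, let $p_0,p_1$ lie over the same point of $S^2$, with $4\le\sigma(p_0)\le\sigma(p_1)$. If $\tau_0=\tau_1+s_j(p_1)-s_j(p_0)\le1$, then*
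$$\Theta_j(p_1,\tau_1)\le\Theta_j(p_0,\tau_0)+C\sqrt{\tau_0}.\tag{8}$$

*Proof.* Let $\Lambda_j<\infty$ be the best constant in the area estimate. Move $p$ from $p_0$ to $p_1$ with velocity $b\,\partial_\sigma$, while $\tau$ decreases at unit rate. Add to (7) the identity
$$\int_{M_j}\operatorname{div}_{M_j}(\kappa\nabla\Psi)+\kappa\vec H\cdot\nabla\Psi=0,$$
and complete the square, as in Huisken's monotonicity formula. This gives
$$\frac{d\Theta_j}{ds}\le\int_{M_j}-\partial_\tau\Psi+\kappa\Big(\operatorname{div}_{M_j}\nabla\Psi+\frac{|\nabla^\perp\Psi|^2}{\Psi}\Big)+\nabla^\top\kappa\cdot\nabla\Psi .$$
In flat space, with $\kappa=1$ and no cutoff, the integrand vanishes. Here $|b'|\le4b$ gives $|\kappa-1|\le Cd$ and $|\nabla\kappa|\le C$. Also $\operatorname{Hess}(d^2/2)=\gamma_0+O(d^2)$. So the integrand is at most $C\tau^{-3/2}e^{-d^2/8\tau}$, and its integral is at most $C\Lambda_j\tau^{-1/2}$. This proves (8) with error $C\Lambda_j\sqrt{\tau_0}$.

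It remains to bound $\Lambda_j$. Fix a small $\tau_*$. Area ratios at radii $R\ge\sqrt{\tau_*}$ are bounded by (6) and Lemma 4.1. At smaller radii they are at most $C\Theta_j(p,R^2)$. Apply the inequality just proved, going backwards until $\tau_0=\tau_*$ or $\sigma(p_0)=4$. There $\Theta_j$ is bounded, by (6) in the first case and by Lemma 4.2 in the second. Hence $\Lambda_j\le C(\tau_*)+C\sqrt{\tau_*}\,\Lambda_j$, which bounds $\Lambda_j$. ∎

The shrinker $\Sigma$ has genus at most $kg$, so (T2) applies. Let $\Xi\subset S^2$ be the union of the links of its conical ends. Let $\Xi_s$ be the curve shortening flow of $\Xi$, with components removed when they become extinct.

**Lemma 5.2.** *Along a subsequence, the $M_j(s)$ converge for $s>0$ to a Brakke flow $\mu_s\le\mathcal H^2\llcorner(\Xi_s\times\mathbb R)$. If $(c'_j)$ is any sequence with $s_j(c'_j)\to\infty$, then $\Phi_j(c'_j)\to2\pi$.*

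*Proof.* The interval on which $b=\bar b$ corresponds to $0\le s\le j$, and $\bar b\to\infty$. So on each compact subset of $\mathcal C\times(0,\infty)$, $M_j(s)$ is a translating mean curvature flow for large $j$. By (6), a subsequence converges to an integral Brakke flow $\mu_s$.

Translating by $c$ in space is the same as shifting time by $c/\bar b\to0$. So the limit is the product of $\mathbb R$ with a Brakke flow of curves in $S^2$, except at countably many times.

For a fixed test function $\eta^2$, (7) gives $\frac d{ds}\int_{M_j(s)}\eta^2\le C(\eta)$ whenever $\sigma_j(s)$ is large. Also, for fixed $\sigma_0$,
$$-s_j(\sigma_0)\to\tau(\sigma_0):=\int_{\sigma_0}^\infty\frac{d\sigma}{\frac12e^{2\sigma}-2},\qquad\text{and}\quad e^{2\sigma_0}\tau(\sigma_0)\to1\ \text{ as }\sigma_0\to\infty.\tag{9}$$
Integrate from $s_j(\sigma_0)$ to $s$. Let $j\to\infty$ and then $\sigma_0\to\infty$. Cylindrical ends contribute no area in this limit, so
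$$\mu_s(\eta^2)\le\int_{\Xi\times\mathbb R}\eta^2+C(\eta)s .$$
Thus the flow of curves is a Brakke flow starting from $\Xi$ with multiplicity one. By avoidance it is supported in $\Xi_s$. For almost every $s$, its multiplicity on each component is a constant integer. The mass of each component is nonincreasing and its length is continuous, so this integer cannot increase. This proves the bound on $\mu_s$.

Two disjoint simple closed curves cannot both bisect the area of $S^2$. So (T4) gives $\lim_{s\to\infty}\operatorname{length}(\Xi_s)\le2\pi$. The last assertion now follows from (5) and (6). ∎

**Lemma 5.3.** *If $\sigma(p_j)\to\infty$ and $\tau_j\to0$, then $\limsup\Theta_j(p_j,\tau_j)\le\lambda_*$.*

*Proof.* We may assume that $s_j(p_j)\to s_*\in[0,\infty]$ and that the projections of the $p_j$ to $S^2$ converge to some $\omega$.

*Case $s_*=0$.* Apply (8) with $\sigma(p_0)=\sigma_0$ fixed. Writing $\Theta_\Sigma$ for the corresponding integral over $\Sigma$, we get
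$$\limsup\Theta_j(p_j,\tau_j)\le\Theta_\Sigma\big((\omega,\sigma_0),\tau(\sigma_0)\big)+C\sqrt{\tau(\sigma_0)}.$$
Let $\sigma_0\to\infty$. By (9) and the area bounds, the right side subconverges to the Gaussian area of a limit of $\Sigma-e^{\sigma_0}\omega$. By (T2) this is at most $\lambda_*$.

*Case $0<s_*<\infty$.* By (T4), the flow $\Xi_s\times\mathbb R$ has Gaussian densities at most $\lambda_*$. Use Lemma 5.2 and upper semicontinuity of Gaussian density.

*Case $s_*=\infty$.* By (4), (5) and Lemma 5.2, the integrals of $|\vec H|^2/b$ and of $|\partial_\sigma^\perp|^2$ over $M_j\cap\{s_j>s_j(p_j)-3\}$ tend to zero. Fix a small $\tau_0$. We have $ds=d\sigma/b$, and $b$ changes by a bounded factor over unit distances. So Fubini's theorem gives times $s'_j\in[s_j(p_j)-\tau_0,\ s_j(p_j)-\tau_0/2]$ with
$$\int_{M_j(s_j')\cap\{|\sigma|<2\}}|\vec H|^2+|\partial_\sigma^\perp|^2\to0.\tag{10}$$
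Any limit of $M_j(s'_j)$ in this slab is the product of an interval with a stationary integral $1$-varifold in $S^2$. That varifold has mass $\lim\Phi_j=2\pi$. The cone over it has density one, so it is a great circle of multiplicity one.

Now (8) gives $\limsup\Theta_j(p_j,\tau_j)\le1+C\sqrt{\tau_0}$, and $\tau_0$ is arbitrary. ∎

The final step is a blow-up to a translator, of the kind used for exact shrinkers in [SW] and in the appendix of [HMW].

**Lemma 5.4.** *There is $\sigma_*$ such that, for all large $j$, every critical point of $\sigma|_{M_j}$ in $\{\sigma\ge\sigma_*\}$ is a nondegenerate local maximum.*

*Proof.* Otherwise there are critical points $p_j$ of another kind with $\sigma(p_j)\to\infty$.

Suppose first that $b(p_j)$ is bounded along a subsequence. Then $s_j(p_j)\ge j$, and (10) holds with $s'_j=s_j(p_j)$. The translates converge to the product of a great circle and an interval, with multiplicity one and bounded mean curvature. By Allard's theorem they converge in $C^1$. So $p_j$ is not critical, a contradiction.

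Hence $b(p_j)\to\infty$. Dilate about $p_j$ by the factor $b(p_j)$. By Lemma 5.3, every limit at this or a smaller scale has entropy at most $\lambda_*<2$. The dilated surfaces have locally bounded curvature. Otherwise point-picking would give a nonflat embedded minimal surface, contradicting (T3).

By (4) and $|b'|\le4b$, they subconverge in $C^2_{\rm loc}$ to an embedded translator with $\vec H=-\partial_\sigma^\perp$. At the origin this translator is orthogonal to $\partial_\sigma$, so it is not a plane. By (T3) it is a bowl soliton with its tip at the origin. The tip is a nondegenerate maximum of $\sigma$. Hence so is $p_j$ for large $j$, a contradiction. ∎

**Proof of Theorem A.** Take $R>e^{\sigma_*}$ with $\partial B_R$ transverse to $\Sigma$. On $M_j\setminus B_R$, all critical points of $-e^{-2\sigma}$, including the pole $\infty$, are nondegenerate maxima. By Morse theory, $M_j\setminus B_R$ is a union of discs.

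By (2), $M_j\cap B_R$ is therefore connected of genus $kg$. By Lemma 4.2, so is $\Sigma\cap B_R$. This holds for arbitrarily large $R$, so $\Sigma$ is connected of genus $kg$. In particular $\Sigma\neq P$, and Lemma 4.2 gives $\Sigma\cap P=Q$. ∎

## 6. Proof of Theorem C

We use nodal domains of linear functions, an idea from Brendle's classification of genus-zero shrinkers [Br]. Let $\Sigma$ be $g$-symmetric of genus $g$, and put $D=\Sigma\cap W\cap\{z\ge0\}$. Like every shrinker, $\Sigma$ is connected. By Hopf's lemma it is transverse to $P$ along $Q\setminus\{O\}$.

**Step 1: $D$ is a disc with at most three sides, minus finitely many points.** Fill in the ends of $\Sigma$ to obtain a closed surface $\bar\Sigma$ with a $G$-action.

For generic large $R$, the component of $\Sigma\cap W\cap\partial B_R$ through $Q_0$ is $\rho$-invariant and crosses $P$ exactly once. So it is an arc from $\Pi_+$ to $\Pi_-$. Hence the end containing $Q_0$, which we call $\infty$, is fixed by $K$.

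The rotation group $\mathbb Z_m\subset K$ therefore has $n\ge2$ fixed points on $\bar\Sigma$. If $\bar\Sigma/\mathbb Z_m$ has genus $g'$, the Riemann–Hurwitz formula gives $(4-n)g\ge2mg'$. Thus $g'=0$ and $n\le4$.

It follows that $\bar\Sigma/K$ is the quotient of a sphere by a reflection, hence a disc. The arc $Q_0$ cuts it into two discs exchanged by $\rho$, and one of these is the closure of $D$. The boundary passes between $\Pi_+$ and $\Pi_-$ only at fixed points of $K$. There are at most two of these besides $O$ and $\infty$, so at most one belongs to the closure of $D$. Thus $D$ has at most three sides, each lying in $Q_0$, $\Pi_+$ or $\Pi_-$.

**Step 2: $x\cdot\nu\neq0$ in the interior of $D$.** Suppose $x\cdot\nu=0$ at an interior point $p$, and let $\ell(x)=x\cdot\nu(p)$. On $\Sigma$, both $\ell$ and $z$ solve
$$\Delta u-\tfrac12x\cdot\nabla u+\tfrac12u=0.$$
The function $\ell$ is not identically zero, and it vanishes to at least second order at $p$. So at least four nodal sectors, of alternating signs, meet at $p$.

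Label the side $Q_0$ by the sign of $\ell$ on it. Label a side in $\Pi_\pm$ by the sign of the outward conormal derivative $\partial_n\ell$, which is constant along that side.

We claim that every component $E$ of $D\cap\{\ell>0\}$ meets a positively labelled side. If not, let $w=\ell$ on $E$ and $w=0$ elsewhere. Then $w=0$ on $Q_0$, and $w\,\partial_n\ell\le0$ on the other sides. Integration by parts gives
$$\int_D\big(|\nabla w|^2-\tfrac12w^2\big)e^{-|x|^2/4}\le0 .$$
On the other hand, $z>0$ on $D\setminus Q_0$, and $\partial_nz=0$ on the other sides. Approximating $w$ by functions compactly supported off $Q_0$ shows that the left side is at least
$$\int_Dz^2\,|\nabla(w/z)|^2\,e^{-|x|^2/4}.$$
So $w/z$ is constant. Since $w(p)=0$, we get $w=0$, a contradiction. In the same way, each negative component meets a negatively labelled side.

Take four consecutive sectors at $p$. They belong to distinct components. Otherwise a loop through $p$ in one component would separate a component of the opposite sign from the boundary. So we can join $p$ to the boundary by four arcs, disjoint except at $p$, that end on sides labelled $+,-,+,-$ in cyclic order. This is impossible with three sides.

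**Conclusion.** By symmetry we can orient $\Sigma$ so that $H=\frac12x\cdot\nu\ge0$ on $\Sigma^+=\Sigma\cap\{z>0\}$. The function $H$ solves
$$\Delta H-\tfrac12x\cdot\nabla H+(|A|^2-\tfrac12)H=0.$$
By the strong maximum principle, $H>0$ on $\Sigma^+$.

Let $\Omega$ be the component of $\mathbb R^3\setminus\Sigma$ out of which $\nu$ points. A ray from $O$ in the upper half-space can meet $\Sigma$ only by leaving $\Omega$ transversally. So it meets $\Sigma$ at most once. ∎

We record three consequences.

**(a)** The sets $\lambda\Omega\cap\{z>0\}$ increase with $\lambda$. By Hopf's lemma, $\nabla H\ne0$ on $Q\setminus\{O\}$.

**(b)** Near $O$, $\Sigma$ is the graph of a solution $u$ of an elliptic equation, with nodal set exactly $Q$. So $u=a_0r^m\sin m\theta+O(r^{m+1})$ with $a_0\neq0$. After reflecting in $P$ if necessary, we may assume $a_0>0$. Near $O$, the region $\Omega$ lies above the graph, and $H$ is $r^m\sin m\theta$ times a positive smooth function.

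**(c)** Near the asymptotic cones, away from $O$, the flow $\sqrt{-t}\,\Sigma$ is smooth up to $t=0$. Apply the parabolic strong maximum principle and Hopf lemma to $z$ and to $H$. It follows that the cones meet $P$ transversally and only along $Q$. Their mean curvature is positive in $\{z>0\}$ and has nonzero gradient on $Q\setminus\{O\}$.

## 7. Proof of Theorem B

We show that symmetric perturbations cannot remove a singularity of genus $g$.

**Proposition 7.1.** *Let $\Sigma$ be a $g$-symmetric shrinker of genus $g$. Let $X_n(t)$ be $G$-invariant unit-regular Brakke flows, on domains exhausting $\mathbb R^3\times\mathbb R$, for $G$-invariant metrics $\gamma_n$ converging smoothly to the Euclidean metric. Suppose that $X_n(t)\cap P=Q$ and that every point of $Q$ is regular at every time. Then the $X_n(t)$ cannot converge to $\sqrt{-t}\,\Sigma$ for $t<0$.*

*Proof.* Suppose they do. Pass to a unit-regular limit flow $X(t)$, $t\in\mathbb R$. We identify flows with their spacetime supports. Let $B$ be the closed unit ball and $\mathcal A=\{\frac12\le|x|\le1\}$. For small $\epsilon>0$ put
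$$\lambda(t)^2=\tfrac23(\epsilon-t),\qquad-\epsilon\le t<\epsilon .$$
We will prove that, for large $n$,
$$X_n(t)\cap B\cap\{z>0\}\subset\lambda(t)\overline\Omega\qquad(-\epsilon\le t<\epsilon).\tag{11}$$

**Step 1: $\lambda(t)\Sigma^+$ is a strict barrier.** This surface moves inwards with Euclidean speed $\frac23H$. So it suffices to show that $H_{\gamma_n}/H\to1$ uniformly on $\lambda\Sigma^+\cap B$ for $0<\lambda\le1$.

Near a point $x$ far out on a conical end of $\lambda\Sigma$, rescale by $1/|x|$. Elsewhere rescale by $1/\lambda$. By (T2) the rescaled pieces form a smoothly precompact family. So on them $H_{\gamma_n}-H\to0$ in every $C^q$ norm, uniformly. This difference vanishes on $Q$ by symmetry.

By Theorem C and (a)–(c), the rescaled $H$ is bounded below away from $Q$ and vanishes to exactly first order on $Q\setminus\{O\}$. Near $O$ it is a nonvanishing multiple of $r^m\sin m\theta$. A smooth function vanishing on $Q$ is divisible by these factors, with quotient depending continuously on it in $C^\infty$. Hence $(H_{\gamma_n}-H)/H\to0$ uniformly.

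**Step 2: (11) holds in $\mathcal A$.** Points of the asymptotic cones in $\mathcal A$ have Gaussian density one at time $0$. So, if $\epsilon$ is small, $X(t)$ is smooth in a neighbourhood of these points for $|t|\le2\epsilon$, and $X_n\to X$ smoothly there [W4]. By (c), the upper half of $X(t)$ moves inwards there with speed at least $c\operatorname{dist}(\cdot,Q)$.

The barrier at time $t$ is $X(-\lambda(t)^2)$, and $-\lambda(t)^2\le t-\epsilon/3$. So the upper half of $X(t)$ lies inside the barrier, at distance at least $c\epsilon\operatorname{dist}(\cdot,Q)$ from it. All these surfaces contain $Q$. Hence $C^1$ convergence gives (11) in this neighbourhood.

In the rest of $\mathcal A$, the measure $X(0)$ vanishes. So $X(t)$ is empty there for $0<t\le2\epsilon$, if $\epsilon$ is small. For $-\epsilon\le t\le0$ it consists of the shrinking cylindrical ends and, at $t=0$, their axes. A cylindrical end contains no ray of $Q$, so it and its axis lie on one side of $P$. For an end in $\{z>0\}$, the region $\Omega$ is on the inside, since $H>0$.

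The upper part of this compact spacetime set therefore lies in the open set $\{(x,t):t<\epsilon/2,\ x\in\lambda(t)\Omega\}$. Convergence of supports gives (11) in the rest of $\mathcal A$.

**Step 3: (11) holds strictly at $t=-\epsilon$.** We have $\lambda(-\epsilon)>\sqrt\epsilon$. By (a), $\sqrt\epsilon\,\Sigma^+$ lies in $\lambda(-\epsilon)\Omega$, and the two surfaces are transverse along $Q\setminus\{O\}$. By (b), their coefficients of $r^m\sin m\theta$ at $O$ are strictly ordered. These conditions persist under smooth perturbations containing $Q$, and $X_n(-\epsilon)\to\sqrt\epsilon\,\Sigma$ smoothly.

**Step 4: (11) persists.** Suppose it holds up to a time $t_*<\epsilon$. At time $t_*$ there is no contact in $\{z>0\}$, by Steps 1–3 and the barrier property of Brakke flows. Along $Q\setminus\{O\}$ both flows are smooth, and Hopf's lemma shows that they are transverse. Hence (11) holds slightly beyond $t_*$ outside any given neighbourhood of $O$.

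Near $O$, $X_n(t)$ is the graph of a smooth function $u_n(\cdot,t)$ with zero set $Q$. It is positive on $L_+$ initially, and hence at all times by continuity. There (11) says
$$u_n(y,t)\ge\lambda(t)\,u\big(y/\lambda(t)\big),\qquad y\in L_+ .\tag{12}$$
On a small sector of $L_+$, for times slightly beyond $t_*$, this holds on the parabolic boundary. By the weak maximum principle it holds inside. This proves (11).

Now fix a large $n$. Since $u_n$ vanishes on $Q$, its Taylor expansion at $O$ begins with $a_n(t)\,r^m\sin m\theta$. By (12),
$$a_n(t)\ge a_0\,\lambda(t)^{1-m}\to\infty\qquad\text{as }t\uparrow\epsilon .$$
This contradicts the regularity of $X_n$ at $(O,\epsilon)$. ∎

**Proof of Theorem B.** We recall what [HMW, §§6 and 8] proves for every $g\ge1$, using stereographic coordinates on $S^2\times\mathbb R$.

1. The family of initial surfaces constructed there contains a closed embedded $G$-invariant surface $M$ that is *critical*. Its flow has a first singularity of positive genus at $(O,T)$, with $T<\infty$. Moreover $M$ is a smooth limit of surfaces $M_n$ in the same class whose flows have no singularities of positive genus.
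2. Every shrinker $\Sigma$ at $(O,T)$ is $g$-symmetric and has genus $g$ or $2g$. Also $\Sigma\setminus P$ has genus $0$, and the entropy of $\Sigma$ is bounded independently of $g$.
3. In a fixed neighbourhood of $O$, and for all time, the flows $M_n(t)$ meet $P$ exactly in $Q$ and are regular along $Q$.
4. The flows $M_n(t)$ are unit-regular and subconverge to a flow that agrees with that of $M$ up to time $T$.

Let $\Sigma$ be as in (2). By (4) and a diagonal argument, suitable parabolic dilations of the flows $M_n(t)$ about $(O,T)$ converge to $\sqrt{-t}\,\Sigma$ for $t<0$. By (3), they satisfy the hypotheses on $X_n$ in Proposition 7.1. So $\Sigma$ cannot have genus $g$. Hence it has genus $2g$. ∎
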